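\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\dg}{d_{\mathrm{GHP}}}
\newcommand{\rt}[1]{\langle #1\rangle}

\title{A short construction of the Aldous diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J80, 60J25; Secondary 60J60, 60C05}
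\keywords{Brownian CRT, Aldous diffusion, R\'emy's algorithm, P\'olya urn, Wright--Fisher diffusion, scaling limit}

\begin{document}

\begin{abstract}
Aldous conjectured in 1999 that his down-up chain on cladograms has a scaling limit: a continuous Markov process on continuum trees, stationary with the law of the Brownian CRT, whose subtree masses follow Wright--Fisher diffusions. Forman, Pal, Rizzolo and Winkel proved this by developing a theory of interval-partition-valued diffusions. We give a short proof of their three main theorems, based on finite Markov chains and P\'olya urns.

The chains of all sizes can be coupled so that, at each time, they form R\'emy's growth process. That process converges fast enough to allow a union bound over all jump times. The coupled chains therefore converge almost surely and locally uniformly in the Gromov--Hausdorff--Prokhorov metric. In particular we obtain functional convergence of the Aldous chain, which had been left open.
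\end{abstract}

\maketitle

\section{Introduction}

Markov chains on leaf-labelled trees are a basic tool of Bayesian phylogenetics, where the trees are often very large. One of the simplest such chains is due to Aldous \cite{Ald00}, who conjectured that it has a continuum limit \cite{Ald99}. Forman, Pal, Rizzolo and Winkel proved the conjecture in a memoir \cite{FPRW23} that completes a series of papers on diffusions of interval partitions. Our aim is to derive the three main theorems of that memoir directly from the discrete chains.

The construction rests on two facts. First, the stationary chains of all sizes can be coupled so that at each time they are nested samples from a single Brownian tree. Second, two such samples, of sizes $n$ and $2n$, are within distance about $n^{-1/4}$ of each other in every $L^p$. The larger chain visits only $O(n^2)$ states per unit time, so the two stay close at all times. The limit is then a uniform limit of processes with vanishing jumps.

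\subsection{Aldous's chain and conjecture}

For a finite non-empty $A\subset\mathbb N$, let $\bT_A$ be the set of binary trees with leaves labelled by $A$ and an extra root vertex of degree one. Write $[n]=\{1,\dots,n\}$ and $\bT_n=\bT_{[n]}$. A tree in $\bT_A$ has $2|A|-1$ edges. We identify an edge with its \emph{clade}, the set of labels that it separates from the root. Each edge $E$ other than the root edge has a parent edge and a sibling edge $E'$. We write $t|_B$ for the tree spanned by the root and the leaves in $B$, with vertices of degree two suppressed. We write $t-j$ for the tree with leaf $j$ deleted, and $t\oplus_E j$ for the tree with a new leaf $j$ attached to the middle of $E$.

The continuous-time \emph{Aldous chain} on $\bT_n$, $n\ge2$, jumps from $t$ to $(t-i)\oplus_E i$ at rate one, for each leaf $i$ and each edge $E$ of $t-i$. There are
\[
\lambda_n=n(2n-3)
\]
such \emph{moves}. Of these, $n$ leave $t$ unchanged, so the jump rate is $2n(n-2)$. The rates are symmetric, so the chain is reversible for the uniform law. The discrete-time Aldous chain makes one uniformly chosen move per step.

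For $t$ with $n$ leaves, let $\rt t$ be the rooted $\mathbb R$-tree with edges of length $n^{-1/2}$ and the uniform probability measure on the leaves. We compare compact rooted $\mathbb R$-trees carrying probability measures by the Gromov--Hausdorff--Prokhorov distance
\begin{equation}\label{eq:ghp}
\dg=\inf_{K,\nu}\max\big\{\tfrac12\operatorname{dis}(K),\,1-\nu(K)\big\}.
\end{equation}
Here $K$ ranges over closed correspondences that pair the roots, $\operatorname{dis}(K)$ is the distortion of $K$, and $\nu$ ranges over couplings of the two measures. The space of isometry classes is complete and separable \cite{Mie09}.

Aldous conjectured that the rescaled chain converges to a continuous Markov process, stationary with the law of the Brownian continuum random tree (BCRT). He also predicted that the masses of the components around finitely many branch points evolve with generator
\begin{equation}\label{eq:G}
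\cG=2\sum_{e,f}x_e(\delta_{ef}-x_f)\,\partial_e\partial_f+2\sum_e(\theta_e-\theta_+x_e)\,\partial_e,
\qquad \theta_+=\sum_e\theta_e .
\end{equation}
The associated \emph{Wright--Fisher diffusion} \cite{Pal13} is the continuous process on the simplex that solves the martingale problem for $\cG$, stopped when a coordinate with $\theta_e<0$ vanishes. For us the coordinates are the edges $e$ of a tree in $\bT_k$, with $\theta_e=-\frac12$ for leaf edges and $\theta_e=\frac12$ for the other, \emph{internal}, edges.

\subsection{The Brownian tree and its reduced $k$-trees}\label{sec:bcrt}

An \emph{interval partition} of mass $m$ is a set of disjoint open subintervals of $[0,m]$ of total length $m$. Its \emph{diversity} is $\lim_{h\downarrow0}\sqrt{\pi h}\,\#\{\text{intervals longer than }h\}$, and we require this limit to exist for every initial segment. Following \cite{FPRW23}, a \emph{$k$-tree} consists of a shape in $\bT_k$, a \emph{top mass} for each leaf, and an interval partition for each internal edge. We topologize interval partitions by the Hausdorff distance between their sets of uncovered points. This gives the same Borel sets as the finer metric used in \cite{FPRW23}; see \cite{FPRWmet}.

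The projection $\pi_k$ removes leaf $k+1$ from a $(k+1)$-tree. If its sibling is a leaf, that leaf absorbs the masses of leaf $k+1$ and of the parent edge. Otherwise the partition on the sibling edge, the top mass of $k+1$ and the partition on the parent edge are concatenated.

A $k$-tree $R$ also defines a weighted $\mathbb R$-tree $S_k(R)$. Each internal edge gets length equal to its diversity. Each interval becomes an atom, whose distance from the upper end of the edge is the diversity to its left. Each top mass becomes an atom at the upper end of its parent edge. For a sequence of $k$-trees put $S(R_k,k\ge1)=\lim_kS_k(R_k)$ if the limit exists, and let it be the one-point tree otherwise.

Let $(\cT,d,\rho,\mu)$ be the BCRT, with the distances of \cite{Ald93} multiplied by $\sqrt2$. It is compact and binary, and $\mu$ is diffuse, has full support and is carried by the leaves. Let $\Sigma_1,\Sigma_2,\dots$ be conditionally i.i.d.\ with law $\mu$, and let $t_n\in\bT_n$ be the shape of the subtree spanned by $\rho,\Sigma_1,\dots,\Sigma_n$. Let $\cR_k\subset\cT$ be spanned by $\rho$ and the branch points of $t_k$. We call the components of $\cT\setminus\cR_k$ \emph{blocks}.

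The \emph{Brownian reduced $k$-tree} $R_k$ has shape $t_k$. Its $i$th top mass is the mass of the block containing $\Sigma_i$. Its partition on an internal edge lists the masses of the blocks attached to the interior of that edge, starting from the end farthest from the root. Then $\pi_kR_{k+1}=R_k$. We use two published facts, neither of which involves dynamics.

\begin{enumerate}[label=(B\arabic*),leftmargin=1.1cm]
\item\label{B1} The sequence $(t_n)$ is R\'emy's growth process \cite{Rem85}: $t_{n+1}$ is obtained by attaching leaf $n+1$ to a uniform edge of $t_n$, and $t_n$ is uniform on $\bT_n$. Almost surely $\rt{t_n}\to\cT$, and the distances in $\rt{t_n}$ between given vertices converge to the corresponding distances in $\cT$. See \cite{Ald93} and \cite[Theorem 5]{CH13}.
\item\label{B2} Almost surely, the distance between two branch points on an edge of $\cR_k$ equals the diversity of the blocks attached between them \cite{PW09}. Thus $S_k(R_k)$ is $\cR_k$ with the projection of $\mu$, and $S(R_k,k\ge1)=\cT$.
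\end{enumerate}

The normalizations agree. Indeed, the number of those blocks hit by $n$ samples is the graph distance in $t_n$ up to a bounded error, and it is asymptotic to $\sqrt n$ times their diversity \cite[Lemma 3.11]{Pit06}.

\subsection{Main results}

The next three theorems contain Theorems 1.5, 1.6 and 1.8 of \cite{FPRW23}, in that order.

\begin{theorem}\label{thm:k}
There are $k$-tree-valued processes $(R_k(s),s\ge0)$, $k\ge1$, on one probability space, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each of them is a Markov process, and so is the whole family.
\item $\pi_kR_{k+1}(s)=R_k(s)$ for all $k$ and $s$.
\item The family is stationary, with the joint law of the Brownian reduced $k$-trees.
\item Let $k\ge2$, let $M_k(s)$ list the $k$ top masses and $k-1$ internal edge masses of $R_k(s)$, and let $\tau_k$ be the first time that a top mass or its left limit is zero. The shape of $R_k$ is constant on $[0,\tau_k)$. Given this shape, $M_k$, frozen at its left limit from time $\tau_k$ on, is a Wright--Fisher diffusion with generator \eqref{eq:G}.
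\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:AD}
The process $S(R_k(s),k\ge1)$, $s\ge0$, has a modification $(\cT(s),s\ge0)$ that
\begin{enumerate}[label=(\roman*)]
\item is stationary with the law of the BCRT,
\item has $\dg$-continuous paths, and
\item has the simple Markov property.
\end{enumerate}
\end{theorem}

This process is the \emph{Aldous diffusion}.

\begin{theorem}\label{thm:lim}
Let $A_n$ be the stationary continuous-time Aldous chain on $\bT_n$. The processes $\rt{A_n}$ can be coupled with the Aldous diffusion so that, almost surely, for all $T<\infty$ and $\gamma<\frac14$,
\[
\sup_{s\le T}\dg\big(\rt{A_n(s)},\cT(s)\big)=O(n^{-\gamma}).
\]
\end{theorem}

\begin{corollary}\label{cor}
The Aldous diffusion is reversible, and its paths are locally H\"older continuous of every index $\gamma<\frac14$. The rescaled stationary discrete-time Aldous chain, making $2n^2$ steps per unit time, converges to it in law in the Skorokhod topology.
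\end{corollary}

The convergence proved in \cite{FPRW23} is that of finite-dimensional distributions, which shows that our process is the same as theirs. Functional convergence and the discrete-time limit are posed there as an open problem (Section 8.4), and the H\"older indices obtained there for $\dg$ are those below $\frac1{12}$. The memoir also contains results beyond its main theorems that we do not reprove. These include $k$-tree evolutions from arbitrary initial states, the existence of exceptional times with non-binary branch points, and the failure of the strong Markov property.

\begin{remark}
Theorem 1.5(iv) of \cite{FPRW23} is written in time $s/4$. With the jump rates above, which are also those of \cite[Section 8.3]{FPRW23}, we find the generator $\cG$ in time $s$. Time $s/4$ gives $\cG/4$, the normalization of \cite{Pal13}. A linear time change affects nothing else in Theorems \ref{thm:k} and \ref{thm:AD}.
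\end{remark}

\subsection{Related literature}

\subsubsection*{The work of Forman, Pal, Rizzolo and Winkel}
The memoir \cite{FPRW23} builds $k$-tree evolutions from stable L\'evy processes marked by squared Bessel excursions. It then proves their consistency, takes a projective limit, and finally finds a consistent family of discrete chains inside the limit. We proceed in the opposite order and start from that family.

The label-swapping rule that makes the family consistent comes from the same authors' paper \cite{FPRW20}. So do the stationarity of the swapped chain, the count $4j-5$ below, and the Markov property of the decorated trees of Section \ref{sec:k}, including the plan of proving it through an intermediate process. We reprove these discrete facts from one bijection, read backwards in time. In that direction the chain is a lookdown process in the spirit of Donnelly and Kurtz \cite{DK96}. The contribution of the present paper is the direct passage from these finite chains to the continuum.

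\subsubsection*{Down-up chains}
Pal \cite{Pal13} studied the Wright--Fisher limits of the masses. L\"ohr, Mytnik and Winter \cite{LMW20} obtained a Feller limit of the unrooted chain on algebraic measure trees, a state space that does not record distances. Relations between chains of different sizes underlie the scaling limits of Borodin and Olshanski \cite{BO09}, Petrov \cite{Pet09}, and F\'eray and Rivera-Lopez \cite{FRL25}. F\'eray and Teyssier \cite{FT26} recently showed that the unrooted chain mixes in order $n^2$ steps.

\subsubsection*{R\'emy's process}
The urn structure of distances in R\'emy's process is well known; see for instance \cite{PRR16}. Curien and Marzouk \cite{CM26} use a variant of the process to construct a different diffusion on Brownian trees.

\subsection{Plan of the paper}

Section \ref{sec:cons} couples the chains. Section \ref{sec:unif} proves that they converge uniformly, which gives the continuous process. Section \ref{sec:markov} proves its Markov property. Section \ref{sec:k} treats the $k$-trees and completes the proofs of the theorems, and Section \ref{sec:further} proves the corollary.

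\section{Projective consistency of the modified Aldous chains}\label{sec:cons}

In this section we relabel the Aldous chain so that chains of different sizes fit together. We write $(i\,j)$ for the transposition of labels $i$ and $j$.

\begin{definition}[\cite{FPRW20}]\label{def:mod}
For a leaf $i$ of $t\in\bT_n$, let $a$ be the least label in the sibling of $\{i\}$. Let $b$ be the least label in the sibling of the parent of $\{i\}$, with $b=0$ if that parent is the root edge. Put $j=J(t,i)=\max\{i,a,b\}$ and $u=(i\,j)t-j$. The \emph{modified Aldous chain} jumps from $t$ to $u\oplus_Ej$ at rate one, for each leaf $i$ and each edge $E$ of $u$.
\end{definition}

If labels are ignored, these are the $\lambda_n$ moves of the Aldous chain.

\begin{proposition}\label{prop:cons}
The uniform law is stationary for the modified chain. There are stationary modified chains $X_n$ on $\bT_n$, $n\ge2$, on one probability space, such that $X_m(s)|_{[n]}=X_n(s)$ for all $n\le m$ and $s\ge0$.
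\end{proposition}

We prove this by describing the moves backwards. Let $j\ge2$, and let $u$ be a tree whose labels include $[j-1]$ but not $j$. A \emph{$j$-slot} of $u$ is a pair $(i,E)$, where $i\le j$ and $E$ is an edge of $u$, such that
\begin{gather}
E\text{ meets }[j-1],\text{ and so does }E'\text{ unless }E\text{ is the root edge};\label{eq:s1}\\
i=j,\quad\text{or}\quad E\cap[j-1]=\{i\},\quad\text{or}\quad E'\cap[j-1]=\{i\}.\label{eq:s2}
\end{gather}
\emph{Filling} the slot produces the tree $(i\,j)(u\oplus_Ej)$.

Each edge of $v=u|_{[j-1]}$ is a path in $u$, and \eqref{eq:s1} selects the edge of this path nearest to the root. Hence $(i,E)\mapsto(i,E\cap[j-1])$ is a bijection from the $j$-slots of $u$ to those of $v$. Since $v$ has $2j-3$ edges and $j-1$ leaves, the number of slots is
\[
c_2=2,\qquad c_j=(2j-3)+2(j-1)=4j-5\quad(j\ge3),\qquad\text{so that}\quad\sum_{j=2}^nc_j=\lambda_n .
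\]
Enumerate the $j$-slots of each $v\in\bT_{j-1}$ once and for all. This also enumerates the $j$-slots of every $u$. For $t\in\bT_n$ and $l\in[c_j]$, let $\Psi_{j,l}(t)$ be obtained by filling the $l$th $j$-slot of $t-j$ if $j\le n$. Let $\Psi_{j,l}(t)=t$ if $j>n$.

\begin{lemma}\label{lem:bij}
Let $t,t^*\in\bT_n$.
\begin{enumerate}[label=(\alph*)]
\item The number of moves of the modified chain from $t$ to $t^*$ equals the number of pairs $(j,l)$ with $j\le n$ and $\Psi_{j,l}(t^*)=t$.
\item $\Psi_{j,l}(t)|_{[k]}=\Psi_{j,l}(t|_{[k]})$ for all $j,l$ and $k\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A move from $t$ to $t^*$ is determined by its leaf $i$. It exists exactly when $(i\,j)t-j=t^*-j$ for $j=J(t,i)$. Fix $j$ and put $u=t^*-j$. The pairs $(t,i)$ with $i\le j$ and $(i\,j)t-j=u$ correspond bijectively to the pairs $(i,E)$ with $i\le j$ and $E$ an edge of $u$, through $t=(i\,j)(u\oplus_Ej)$. In this tree, $a$ and $b$ are the least elements of $(i\,j)E$ and $(i\,j)E'$. Neither $E$ nor $E'$ contains $j$, so $a,b\le j$ is equivalent to \eqref{eq:s1}. Given that, $j\in\{i,a,b\}$ is equivalent to \eqref{eq:s2}. Thus $J(t,i)=j$ if and only if $(i,E)$ is a $j$-slot.

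(b) We may assume $j\le n$. If $k\ge j$, then $(i,E)\mapsto(i,E\cap[k])$ takes the $l$th slot of $t-j$ to the $l$th slot of $t|_{[k]}-j$, and both the insertion and the transposition commute with restriction to $[k]$.

If $k<j$, first restrict to $[j]$. It then suffices to show that filling a slot $(i,E)$ of $v\in\bT_{j-1}$ and deleting $j$ gives back $v$. This is clear if $i=j$. If $E=\{i\}$, then $i$ and $j$ are siblings and the transposition has no effect. If $E'=\{i\}$, then $i$ and $j$ are attached at the two consecutive vertices below $E$, and deleting either one leaves the other as the sibling of $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cons}]
By (a), every tree is entered by $\sum_{j\le n}c_j=\lambda_n$ moves, which is also the number of moves leaving it. So the uniform law is stationary, and the time reversal of the stationary chain applies each map $\Psi_{j,l}$ at rate one. By (b), the restriction of this reversed chain to $[n-1]$ is the reversed chain on $\bT_{n-1}$. Reversing time again, we see that the laws of the stationary chains are consistent under restriction. Kolmogorov's extension theorem, applied to the spaces of c\`adl\`ag paths, gives the coupling.
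\end{proof}

We fix this coupling from now on, with $X_1$ constant, and write $X(s)=(X_n(s),n\ge1)$. The process $X$ is stationary. Since $X_n(s)$ is uniform and determines $X_1(s),\dots,X_{n-1}(s)$,
\begin{equation}\label{eq:fixed}
X(s)\overset{d}{=}(t_n,n\ge1)\qquad\text{for each }s\ge0 .
\end{equation}
The process $X$ is also Markov. Indeed, for $m\ge n$, the conditional law of $X_n(s+h)$ given $(X_m(r),r\le s)$ depends only on $X_m(s)$, and we can let $m\to\infty$ by martingale convergence.

\section{The Aldous diffusion as a uniform limit}\label{sec:unif}

In this section we bound the speed of convergence in R\'emy's process and deduce that $\rt{X_n(s)}$ converges uniformly in $s$. Throughout, $p\ge2$ is an integer. Constants $C$ may depend on $p$ and $\gamma$, but not on the sizes of the trees.

\subsection{Urns in R\'emy's process}

Let $\kappa\in\{1,2\}$. For $l\ge r$, suppose that $t_l$ determines a set of $U_l\ge1$ of its edges. We call $(U_l,l\ge r)$ a \emph{$\kappa$-count} if $U_{l+1}=U_l+\kappa\xi_l$, where $\xi_l$ is the indicator that leaf $l+1$ is attached to an edge of this set. For example, the graph distance between two distinct vertices of $t_r$ is a $1$-count.

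\begin{lemma}\label{lem:urn}
Every $\kappa$-count satisfies
\begin{align}
\|U_l\|_p&\le C(l/r)^{\kappa/2}&&\text{if }U_r=1,\label{eq:mom}\\
\big\|m^{-\kappa/2}U_m-n^{-\kappa/2}U_n\big\|_p&\le Cn^{-\kappa/2}\|U_m\|_p^{1/2}&&\text{if }r\le n\le m\le2n.\label{eq:fluct}
\end{align}
\end{lemma}

\begin{proof}
Put $q_l=\bE[\xi_l\mid t_l]=U_l/(2l-1)$. The polynomial $g(x)=x(x+\kappa)\cdots(x+(p-1)\kappa)$ satisfies $g(x+\kappa)-g(x)=p\kappa g(x)/x$. Hence
\[
\bE g(U_{l+1})=\Big(1+\frac{p\kappa}{2l-1}\Big)\bE g(U_l).
\]
Multiplying these factors and using $x^p\le g(x)$ gives \eqref{eq:mom}.

Since $1+\kappa/(2l-1)=(1+1/l)^{\kappa/2}+O(l^{-2})$ and $U_l\le2l$, we have
\[
\frac{U_{l+1}}{(l+1)^{\kappa/2}}-\frac{U_l}{l^{\kappa/2}}=\frac{\kappa(\xi_l-q_l)}{(l+1)^{\kappa/2}}+O(l^{-1-\kappa/2}),
\]
with a deterministic bound on the error. Sum over $n\le l<m$. The errors add up to $O(n^{-\kappa/2})$. The main terms are martingale differences, and
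\[
\sum_{l=n}^{m-1}(\xi_l-q_l)^2\le\sum_{l=n}^{m-1}(\xi_l+q_l)\le2U_m .
\]
Burkholder's square function inequality now gives \eqref{eq:fluct}.
\end{proof}

Let $k\le l$. An edge $e$ of $t_k$ becomes a path in $t_l$. This path, with all subtrees attached to its interior, is the \emph{cell} of $e$. If the cell contains $N_e(l)$ leaves, then it has
\begin{equation}\label{eq:edges}
2N_e(l)+2\theta_e\quad\text{edges}.
\end{equation}
This number is a $2$-count that starts from $1$ at $l=k$. So Lemma \ref{lem:urn} gives
\begin{equation}\label{eq:mass}
\big\|N_e(m)/m-N_e(n)/n\big\|_p\le C(nk)^{-1/2},\qquad k\le n\le m\le2n .
\end{equation}
Here and below, the edges and vertices of each tree in $\bT_k$ are enumerated in some fixed way.

\begin{proposition}\label{prop:rate}
For all $p$ and $\gamma<\frac14$, and $n\le m\le2n$,
\[
\big\|\dg(\rt{t_n},\rt{t_m})\big\|_p\le Cn^{-\gamma}.
\]
\end{proposition}

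\begin{proof}
Let $\delta_k(l)$ be the largest graph diameter of a cell in $t_l$. Every point of the cell of $e$ lies on the path of $e$, or on the path that joins some leaf $i\in\{k+1,\dots,l\}$ to the subtree spanned by the root and $[k]$. The length of the path of $e$ is a $1$-count starting from $1$ at time $k$. The length of the joining path for $i=k+1$ is a $1$-count starting from $1$ at time $k+1$. For other $i$ it has the same law, because the law of $t_l$ is invariant under relabelling. There are at most $2l$ paths in all, so \eqref{eq:mom} gives
\begin{equation}\label{eq:diam}
\|\delta_k(l)\|_p\le Cl^{1/p}(l/k)^{1/2}.
\end{equation}
For $k=1$ this bounds the diameter of the whole tree.

Now take $k=\lceil\sqrt n\,\rceil$. Let $\Delta$ be the largest difference between the distances in $\rt{t_n}$ and in $\rt{t_m}$ of a pair of vertices of $t_k$. There are $O(n)$ pairs, and each graph distance is a $1$-count that is at most $\delta_1(m)$ at time $m$. By \eqref{eq:fluct} and \eqref{eq:diam},
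\[
\|\Delta\|_p\le Cn^{1/p}\,n^{-1/2}\,\|\delta_1(m)\|_p^{1/2}\le Cn^{-1/4+2/p}.
\]

Let $K$ pair a point of $\rt{t_n}$ with a point of $\rt{t_m}$ whenever they lie in cells of the same edge. Moving each point to an endpoint of that edge shows that
\[
\operatorname{dis}(K)\le 2\delta_k(n)/\sqrt n+2\delta_k(m)/\sqrt m+\Delta .
\]
The two measures have a coupling $\nu$ with $\nu(K)\ge\sum_e\min\{N_e(n)/n,\,N_e(m)/m\}$. Therefore
\[
\dg(\rt{t_n},\rt{t_m})\le\frac{\delta_k(n)}{\sqrt n}+\frac{\delta_k(m)}{\sqrt m}+\Delta+\sum_e\Big|\frac{N_e(m)}m-\frac{N_e(n)}n\Big| .
\]
By \eqref{eq:mass} and \eqref{eq:diam}, every term has $L^p$ norm at most $Cn^{-1/4+2/p}$. Since $L^p$ norms increase with $p$, taking $p$ large proves the claim.
\end{proof}

\subsection{From one time to all times}

\begin{proposition}\label{prop:unif}
Let $\phi_n$ map $\bT_n$ into a complete metric space with metric $d$, and let $\gamma>0$. Suppose that for each $p$,
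\[
\|d(\phi_n(t_n),\phi_m(t_m))\|_p\le Cn^{-\gamma}\qquad\text{for all large }n\text{ and }n\le m\le2n .
\]
Then almost surely $\phi_n(X_n(s))$ converges as $n\to\infty$, uniformly for $s$ in compact intervals, with error $O(n^{-\gamma'})$ for every $\gamma'<\gamma$.
\end{proposition}

\begin{proof}
Fix $T$ and $\gamma'\in(0,\gamma)$, and put
\[
Z_n=\max_{n\le m\le2n}\ \sup_{s\le T}\ d\big(\phi_n(X_n(s)),\phi_m(X_m(s))\big).
\]
The distance here is a function of $X_m(s)$. In law, $X_m$ is a stationary discrete-time chain run by an independent Poisson clock of rate $\lambda_m$. It makes $\lambda_mT$ moves on average by time $T$, and the state after any given number of moves is uniform. Bounding maxima by sums, we get
\[
\bE Z_n^p\le(n+1)(1+\lambda_{2n}T)\,Cn^{-\gamma p}=O(n^{3-\gamma p}).
\]
If $(\gamma-\gamma')p>3$, then $\sum_r(2^{r\gamma'}Z_{2^r})^p$ has finite mean. So $Z_{2^r}=O(2^{-r\gamma'})$ almost surely, and the triangle inequality along the powers of two completes the proof.
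\end{proof}

By Propositions \ref{prop:rate} and \ref{prop:unif}, we can define
\begin{equation}\label{eq:def}
\cT(s)=\lim_{n\to\infty}\rt{X_n(s)}\qquad\text{for all }s\ge0 .
\end{equation}
We check in Section \ref{sec:k} that this is a modification of $S(R_k(s),k\ge1)$.

\begin{proof}[Proof of Theorem \ref{thm:lim} and Theorem \ref{thm:AD}(i)--(ii)]
The process $\rt{X_n}$ has the law of $\rt{A_n}$, so Theorem \ref{thm:lim} follows from the error bound in Proposition \ref{prop:unif}. The limit is stationary because $X$ is. By \eqref{eq:fixed} and \ref{B1}, each $\cT(s)$ is a BCRT.

Suppose that $t,t^*\in\bT_n$ differ by one move. Up to labels, both are obtained by attaching a leaf to the same tree $u$. Contracting the new leaf edge and one adjacent edge maps each of them onto $u$, and shortens graph distances by at most $2$. Pairing points with the same image gives a correspondence of distortion at most $2n^{-1/2}$ that matches $n-1$ of the leaves. By \eqref{eq:ghp}, $\dg(\rt t,\rt{t^*})\le n^{-1/2}$. So the jumps of $\rt{X_n}$ vanish as $n\to\infty$, and the uniform limit \eqref{eq:def} is continuous.
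\end{proof}

\section{The Markov property of the limit}\label{sec:markov}

A limit of Markov processes need not be Markov. The following criterion covers both the Aldous diffusion and the $k$-tree evolutions. We use \emph{Dynkin's criterion} for finite chains. Suppose that, for a function $w$, the rates from a state $x$ into the other level sets of $w$ depend only on $w(x)$. Then the image of the chain under $w$ is Markov in the filtration of the original chain.

\begin{lemma}\label{lem:markov}
For large $n$, let $V_n(s)=v_n(X_n(s))$ and $W_n(s)=w_n(V_n(s))$, where the $w_n$ take values in one separable metric space. Suppose that $W_n(s)\to W(s)$ almost surely for each $s$, and that:
\begin{enumerate}[label=(\alph*)]
\item $V_n(s)$ is a function of $V_{n+1}(s)$;
\item $V_n$ is a Markov chain, and $w_n$ satisfies Dynkin's criterion for it;
\item conditionally on $W(0)$, the sequence $(W_n(0))$ has the law of $(g_n(\zeta_1,\dots,\zeta_n))$, where the $\zeta_i$ are i.i.d.\ and each $g_n$ is symmetric.
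\end{enumerate}
Then $W$ is a Markov process. In (c), the functions $g_n$ and the law of the $\zeta_i$ may depend on $W(0)$.
\end{lemma}

\begin{proof}
Fix $s,h\ge0$ and a bounded continuous $f$. By (a), the $\sigma$-fields $\cF_n=\sigma(V_n(r),r\le s)$ increase to a limit $\cF$. Up to null sets, $W(r)$ is $\cF$-measurable for every $r\le s$. By (b), there are functions $f_n$ such that
\[
f_n(W_n(s))=\bE\big[f(W_n(s+h))\mid\cF_n\big]\longrightarrow\bE\big[f(W(s+h))\mid\cF\big]\quad\text{in }L^1,
\]
where we have used bounded convergence and martingale convergence. Along a subsequence the convergence is almost sure. So the limit is almost surely equal to a tail-measurable function of the sequence $(W_n(s))_n$. By (c), stationarity and the Hewitt--Savage zero-one law, this tail is trivial conditionally on $W(s)$. The limit is therefore almost surely a function of $W(s)$, which is the Markov property.
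\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AD}(iii)]
Take $V_n=X_n$ and $W_n=\rt{X_n}$. Condition (a) is the consistency of the chains. Condition (b) holds because $\rt t$ carries the same information as the unlabelled tree, and the moves of Definition \ref{def:mod} act on unlabelled trees without regard to the labels. Condition (c) holds by \eqref{eq:fixed} and \ref{B1}: given $\cT$, the tree $\rt{t_n}$ is a symmetric function of the i.i.d.\ points $\Sigma_1,\dots,\Sigma_n$.
\end{proof}

\section{The $k$-tree evolutions and their Wright--Fisher masses}\label{sec:k}

In this section we obtain $R_k(s)$ as a limit of functions of $X_n(s)$ and prove Theorem \ref{thm:k}. The $1$-tree $R_1(s)$ is just a top mass equal to one, so we fix $k\ge2$ and let $n\ge k$. Call the labels in $[k]$ \emph{low} and the others \emph{high}.

\subsection{Collapsed and decorated trees}

The \emph{blocks} of $t\in\bT_n$ are its maximal clades with at most one low label. They partition $[n]$. A block is a \emph{top block} if it has a low label, and a \emph{spinal block} otherwise. A block of size $m$ contains $2m-1$ edges. The edges outside the blocks form the \emph{skeleton}.

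The \emph{collapsed tree} $\sC(t)$ is obtained by replacing the subtree on each block $B$ by a single leaf labelled with the set $B$. The \emph{decorated tree} $\sD(t)$ is obtained from $\sC(t)$ by recording, for each block, only its size divided by $n$ and its low label, if any. It is a $k$-tree with shape $t|_{[k]}$ and finite interval partitions.

Consider a move of the modified chain that selects the leaf $i$, with $a,b,j$ as in Definition \ref{def:mod}. The swap and deletion fall into one of three cases.

\begin{enumerate}[label=(D\arabic*),leftmargin=1.1cm]
\item\label{D1} \emph{$\{i\}$ is not a top block.} If $i$ is high, so is $j$. If $i$ is low, its sibling lies in its block, so $a>k$; and if $b>k$, then $b$ lies in that block too. In both situations $j$ is high and the swap does not change $\sD(t)$. The block of $i$ loses one leaf, and disappears if it becomes empty.
\item\label{D2} \emph{$\{i\}$ is a top block and $b>k$.} Then $a\le k$ and $j=b$, and the sibling of the parent of $\{i\}$ is a spinal block. The block $\{i\}$ is removed, and this spinal block becomes the top block of $i$, keeping its size.
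\item\label{D3} \emph{$\{i\}$ is a top block and $b\le k$.} Then $j$ is low and is determined by $i$ and $t|_{[k]}$. The block $\{i\}$ is removed and label $j$, if different from $i$, is renamed $i$. Nothing else changes.
\end{enumerate}

\begin{lemma}\label{lem:coll}
$\sC(X_n)$ is a Markov chain, and the map from collapsed to decorated trees satisfies Dynkin's criterion for it.
\end{lemma}

\begin{proof}
Time reversal preserves the Markov property. For the first claim it is therefore enough to check Dynkin's criterion for the reversed chain. We show that, for each $j\le n$, the multiset $\{\sC(\Psi_{j,l}(t)):l\in[c_j]\}$ depends only on $\sC(t)$.

Let $u=t-j$. Let $\hat u$ be $\sC(t)$ with $j$ removed from its block, and with that leaf deleted if the block becomes empty. Then $u$ arises from $\hat u$ by expanding each leaf into a subtree with at most one low label. The $j$-slots $(i,E)$ of $u$ are of two kinds.

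Suppose that $E$ is an edge of $\hat u$. Then so is $E'$, if it exists, and conditions \eqref{eq:s1}--\eqref{eq:s2} can be read from $\hat u$. Filling the slot gives an expansion of $(i\,j)(\hat u\oplus_Ej)$. Since $i\le j$, each leaf of the latter tree still carries at most one low label. So the resulting collapsed tree is determined by $\hat u$, $i$ and $E$.

Otherwise $E\cup E'$ is contained in the label set $B$ of a leaf of $\hat u$. By \eqref{eq:s1}, $m=|B\cap[j-1]|\ge2$. As $B$ has at most one low label, $j$ is high. By \eqref{eq:s2}, $i\in B\cup\{j\}$, so filling the slot simply adds $j$ to the block $B$. There are $2m-2$ such slots with $i=j$ and $2m$ with $i<j$, whatever the subtree on $B$. This proves the first claim.

Since $X_n(s)$ is uniform, the rates of $\sC(X_n)$ from a state $c$ are the rates of $X_n$ averaged over the trees $t$ with $\sC(t)=c$. This means that the subtrees on the blocks are independent and uniform. By \ref{D1}--\ref{D3}, the effect of the swap and deletion on the decorated tree depends only on $\sD(t)$ and on the block selected.

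It remains to consider the reinsertion of $j$. In cases \ref{D1} and \ref{D2}, $j$ is high. It enlarges a block of size $m$ in $2m-1$ ways, and creates a spinal block of size one on each skeleton edge. In case \ref{D3}, $j$ is low and the subtrees on the remaining blocks are still uniform. On a skeleton edge, $j$ creates a top block of size one. In a spinal block of size $m$, it creates a top block of size $m+1$. In a top block of size $m$, it creates a uniform subtree with $m+1$ leaves, two of them low; the law of the decorated version of this subtree depends only on $m$ and those two labels. In all cases the rates depend only on $\sD(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:k}(i)--(iii)]
In the setting of Section \ref{sec:bcrt}, the blocks of $t_n$ correspond to the blocks of $\cT$ that contain one of $\Sigma_1,\dots,\Sigma_n$. Given $R_k$, the high labels choose their blocks independently, with probabilities equal to the block masses. The tree $\sD(t_n)$ is a symmetric function of these choices. If we lay the blocks side by side in $[0,1]$ and make the choices with uniform random points, the Glivenko--Cantelli theorem shows that $\sD(t_n)\to R_k$ almost surely.

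By \eqref{eq:fixed}, for each $s$ we may define
\[
R_k(s)=\lim_{n\to\infty}\sD(X_n(s))\qquad\text{almost surely},
\]
and then
\begin{equation}\label{eq:joint}
\big(X(s),\,\cT(s),\,(R_k(s))_{k\ge1}\big)\overset{d}{=}\big((t_n)_{n\ge1},\,\cT,\,(R_k)_{k\ge1}\big).
\end{equation}
With the stationarity of $X$, this gives (iii). It also gives (ii) almost surely at each time. We choose a version for which (ii) holds at all times at the end of this section.

For (i), apply Lemma \ref{lem:markov} with $V_n=\sC(X_n)$ and $W_n=\sD(X_n)$. Condition (a) holds because $\sC(X_n(s))$ is obtained from $\sC(X_{n+1}(s))$ by removing $n+1$ from its block. Condition (b) is Lemma \ref{lem:coll}, and (c) was just checked. The whole family is Markov because, at each time, it almost surely determines and is determined by $X(s)$.
\end{proof}

By \eqref{eq:joint} and \ref{B2}, $S(R_k(s),k\ge1)=\cT(s)$ almost surely for each $s$. This completes the proof of Theorem \ref{thm:AD}.

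\subsection{The masses around branch points}

For an edge $e$ of $X_k(s)$, let $M^n_e(s)$ be the proportion of the leaves of $X_n(s)$ that lie in the cell of $e$. For other subsets $e\subseteq[k]$ put $M^n_e(s)=0$. By \eqref{eq:mass} and Proposition \ref{prop:unif}, almost surely $M^n$ converges locally uniformly to a c\`adl\`ag process $M=M_k$. For each $s$, the vector $M(s)$ almost surely lists the top masses and edge masses of $R_k(s)$. By \eqref{eq:joint}, these are the masses of the parts into which $k-1$ branch points cut $\cT(s)$, as in Aldous's conjecture.

\begin{proof}[Proof of Theorem \ref{thm:k}(iv)]
Let $\tau^\varepsilon_n$ and $\tau^\varepsilon$ be the first times that some top mass of $M^n$, respectively $M$, is at most $\varepsilon$. For $n>1/\varepsilon$, no top block is a singleton before time $\tau^\varepsilon_n$. So all moves up to and including that time are in case \ref{D1}. These moves do not change $X_k$. By \eqref{eq:edges}, they transfer a leaf from cell $e$ to cell $f\ne e$ at rate $nx_e(2nx_f+2\theta_f)$ when $M^n=x$.

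Condition on $X_k(0)$. Up to time $\tau_n^\varepsilon$, the generator of $X_n$ acts on a smooth function $g$ of $M^n$ as
\begin{align*}
\cG_ng(x)&=\sum_{e\ne f}nx_e(2nx_f+2\theta_f)\Big[g\Big(x+\frac{\mathbf 1_f-\mathbf 1_e}n\Big)-g(x)\Big]\\
&=\sum_{e,f}\Big[2x_e\theta_f(\partial_f-\partial_e)+x_ex_f(\partial_f-\partial_e)^2\Big]g(x)+O(1/n)\\
&=\cG g(x)+O(1/n),
\end{align*}
uniformly in $x$. The terms of order $n$ cancel by antisymmetry in $e$ and $f$.

By uniform convergence, for $0<\eta<\varepsilon$ and $T<\infty$ we have
\[
\tau^{\varepsilon+\eta}\wedge T\ \le\ \tau_n^\varepsilon\wedge T\ \le\ \tau^{\varepsilon-\eta}\wedge T\qquad\text{for all large }n .
\]
This has two consequences. First, for every $\varepsilon$, the shape $X_k$ is constant and $M$ is continuous up to and including time $\tau^\varepsilon$. Hence $\tau^\varepsilon\uparrow\tau_k$ as $\varepsilon\downarrow0$, and a top mass has left limit zero at $\tau_k$ if this time is finite. Second, since $\tau^\varepsilon$ is monotone in $\varepsilon$, we have $\tau_n^\varepsilon\to\tau^\varepsilon$ almost surely for all but countably many $\varepsilon$. For such $\varepsilon$, the martingales
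\[
g(M^n(s\wedge\tau^\varepsilon_n))-\int_0^{s\wedge\tau_n^\varepsilon}\cG_ng(M^n(r))\,dr
\]
converge almost surely and boundedly, for each $s$. Testing their increments against bounded continuous functions of earlier values of $M^n(\cdot\wedge\tau^\varepsilon_n)$, we find that $M(\cdot\wedge\tau^\varepsilon)$ solves the martingale problem for $\cG$ stopped at $\tau^\varepsilon$.

This stopped problem has a unique solution for each initial law. To see this, multiply the drift of $\cG$ by a smooth non-negative function that equals $1$ where all top masses are at least $\varepsilon$, and equals $0$ where one of them vanishes. The new drift $\beta$ is Lipschitz, with $\sum_e\beta_e=0$ and $\beta_e\ge0$ on $\{x_e=0\}$. For any such drift the Wright--Fisher martingale problem on the simplex is well posed \cite[Theorem 8.2.8]{EK86}, and hence so is the stopped problem \cite[Theorem 4.6.1]{EK86}. Letting $\varepsilon\downarrow0$ identifies $M$, up to time $\tau_k$, as the Wright--Fisher diffusion.

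Finally, we choose a version of the $k$-trees for which (ii) and (iv) hold at all times simultaneously. Call $s$ \emph{bad} if the limits $R_k(s)$, $k\ge1$, fail to form a consistent family of $k$-trees with shapes $X_k(s)$ and masses $M_k(s)$. A fixed time is almost surely not bad, so we may redefine the family at bad times without changing its finite-dimensional laws. Put $\tau_1=\infty$. Since $\tau_k$ is at most the first jump time of $X_k$, we have $\tau_k\to0$ almost surely. For a bad $s>0$, let $k^*$ be the largest $k$ with $\tau_k>s$. Give $R_{k^*}(s)$ the shape $X_{k^*}(s)$, the masses $M_{k^*}(s)$ and at most one interval per edge. Project it to define $R_k(s)$ for $k<k^*$, and attach leaves of mass zero to define $R_k(s)$ for $k>k^*$. The family is now consistent at all times, and $R_k(s)$ has shape $X_k(s)$ and masses $M_k(s)$ whenever $s<\tau_k$.
\end{proof}

\section{Further properties}\label{sec:further}

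We finish by proving the three assertions of Corollary \ref{cor}. The H\"older estimate is a discrete form of a comparison used in \cite[Section 7.5]{FPRW23}: over a short time, a large set of sampled leaves stays in place.

\begin{proof}[Proof of Corollary \ref{cor}]
The stationary Aldous chains are reversible, and this passes to the limit in Theorem \ref{thm:lim}.

The chain $A_n$ is the discrete-time chain run by a Poisson clock of rate $\lambda_n\sim2n^2$. The time of step $\lfloor2n^2s\rfloor$ converges to $s$ in probability, locally uniformly in $s$. Since the limit in Theorem \ref{thm:lim} is continuous, the discrete-time chain converges to it as well.

For H\"older continuity, fix $\gamma<\frac14$, take $h$ small and put $n=\lfloor1/(8h)\rfloor$. Let $I$ be the set of labels that $A_n$ does not select during $[0,h]$. Labels are selected independently, each with probability at most $2nh\le\frac14$. By Hoeffding's inequality, $|I|<n/2$ has probability at most $e^{-n/8}$.

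Reattaching a given leaf to a uniform edge preserves the uniform law. So, conditionally on $I$, both $A_n(0)$ and $A_n(h)$ are uniform, and they have the same restriction to $I$. On $\{|I|\ge n/2\}$ we compare each of them with this restriction by Proposition \ref{prop:rate}. On the complement we use the deterministic bound $O(\sqrt n)$ on the distance. This gives
\[
\big\|\dg(\rt{A_n(0)},\rt{A_n(h)})\big\|_p\le Cn^{-\gamma}.
\]
Summing Proposition \ref{prop:rate} over $n,2n,4n,\dots$ gives $\|\dg(\rt{X_n(s)},\cT(s))\|_p\le Cn^{-\gamma}$ for each $s$. Hence $\|\dg(\cT(0),\cT(h))\|_p\le Ch^\gamma$ for every $p$. Stationarity and the Kolmogorov--Chentsov theorem complete the proof.
\end{proof}

\end{document}
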